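\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\def\RR{{\mathbb R}}\def\ZZ{{\mathbb Z}}
\def\cA{{\mathcal A}}\def\cB{{\mathcal B}}\def\cF{{\mathcal F}}
\def\cN{{\mathcal N}}\def\cO{{\mathcal O}}
\def\GL{\operatorname{GL}}\def\dist{\operatorname{dist}}\def\vep{\varepsilon}
\newtheorem{main}{Theorem}\renewcommand{\themain}{\Alph{main}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Continuity of the Lyapunov exponents of smooth cocycles]{Continuity of the Lyapunov exponents of Anosov diffeomorphisms and smooth cocycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that all the Lyapunov exponents of a volume-preserving Anosov diffeomorphism vary continuously in the $C^\infty$ topology, in every dimension. The same is true for arbitrary smooth $\GL(d)$-cocycles over such maps, and over hyperbolic sets of surfaces with any H\"older equilibrium state. No fiber-bunching, domination or irreducibility is assumed. The theorem of Avila, Eskin and Viana on random products of finitely many matrices is the locally constant case.
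\end{abstract}

\maketitle

\part{Lyapunov exponents and smooth cocycles}

\section{Introduction}

\subsection*{Lyapunov exponents}
Let $f$ preserve an ergodic probability measure $\mu$, and let $A$ be a function with values in $\GL(d,\RR)$. The Lyapunov exponents $\lambda_1\ge\dots\ge\lambda_d$ of this cocycle are the almost sure growth rates of the singular values of
$$A^n(x)=A(f^{n-1}x)\cdots A(x).$$
The sums $\lambda_1+\dots+\lambda_i$ are upper semicontinuous functions of the data. The problem is to decide when they can drop.

In low regularity they drop unless domination prevents it, by theorems of Ma\~n\'e, Bochi and Viana \cite{Bo,BV}. Smoothness alone is no cure. Over rotations the exponents are continuous for analytic cocycles \cite{BJ}, but not for $C^\infty$ ones \cite{WY}.

For independent random products, continuity was obtained at irreducible points by Furstenberg and Kifer \cite{FK} and Hennion \cite{He}, in dimension two by Bocker and Viana \cite{BoV}, and in general by Avila, Eskin and Viana \cite{AEV}. Less is known when the matrices vary with the point of a hyperbolic system. Backes, Brown and Butler \cite{BBB} proved continuity for fiber-bunched cocycles with $d=2$, as conjectured by Viana \cite{Vi}. Further two-dimensional results appear in \cite{MV,FM,Bu2}. Without bunching there are discontinuities in H\"older topologies \cite{BoV,Bu1}. The role of this condition is singled out in \cite{AEV} as a major open question.

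\subsection*{Continuity theorem}
We show that for smooth cocycles bunching can be dispensed with, whatever the dimension. The base map may vary too, and so the result applies to derivatives.

\begin{main}\label{A}
Let $M$ be a compact connected manifold with a smooth volume. Each Lyapunov exponent with respect to volume is a continuous function on the space of volume-preserving $C^\infty$ Anosov diffeomorphisms of $M$, with the $C^\infty$ topology.
\end{main}

In the $C^1$ topology, continuity at an Anosov map forces its Oseledets splitting to be dominated \cite{BV}. Theorem~\ref{A} also differs from the entropic continuity theorems of \cite{BCS,BLT}. Those concern the sum of the positive exponents, which for an Anosov map is the integral of a continuous function. Here the issue is how that sum is divided among the individual exponents.

Theorem~\ref{A} is a special case of Theorem~\ref{B} below, which deals with general smooth cocycles. Theorem~\ref{B} also contains the finitely supported case of \cite{AEV}, by a different proof, and its analogue for mixing Markov chains.

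\subsection*{Slow fields and defects}
For random products, the obstacle to continuity is an invariant subspace with submaximal growth \cite{FK}, called the equator in \cite{AEV}. The arguments of \cite{AEV,BBB} study stationary measures near the equator of the limiting cocycle. Without holonomies we have no such random walk on a compact space, and no reason to expect a continuous equator.

Instead, we attach to the \emph{perturbed} cocycle an equator at a finite time scale. It is almost invariant, and the rare places where invariance fails are called defects. We prove that an isolated defect of a smooth cocycle is harmless, and that pairs of nearby defects are too rare to matter.

Several of our tools have a history. Approximation by Taylor polynomials along unstable leaves is Yomdin's method \cite{Yo}, and Lemma~\ref{regen} is close in spirit to Burguet's geometric times \cite{Bur}. Lemma~\ref{aux} combines Journ\'e's interpolation on grids \cite{Jo} with the dimension count of Siegel's lemma. The last step is a form of the avalanche principle of Goldstein and Schlag \cite{GS}; see also \cite{DK}.

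\subsection*{Further perspectives}
We need the measure not to concentrate near zero sets of polynomials. This holds for volume and on surfaces, but we do not treat arbitrary equilibrium states on higher-dimensional manifolds. Nor do we treat H\"older cocycles, or the random products with infinite support that are covered by \cite{AEV}.

\subsection*{Quantitative regularity}
Near a cocycle with simple top exponent, the proof gives a locally uniform log-H\"older modulus (Corollary~\ref{modulus}). For random products, pointwise H\"older bounds at such points are due to Tall and Viana \cite{TV} when $d=2$, and to Barrientos \cite{Ba} in general.

\section{Statement of main result}

A \emph{hyperbolic system} $(f,\Lambda,\mu)$ consists of a $C^\infty$ diffeomorphism $f$ of a compact manifold $M$, an infinite, topologically mixing, locally maximal hyperbolic set $\Lambda$, and the equilibrium state $\mu$ of a H\"older function $\varphi:\Lambda\to\RR$. Up to a bounded factor, $\mu$ is locally the product of measures $\mu^s$ and $\mu^u$ on the stable and unstable leaves \cite{Bow,Le}. Let $W^*_\rho(x)$, $*\in\{s,u\}$, be the ball of radius $\rho$ in the leaf of $x$.

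Borrowing a word from \cite{KLW}, we call the system \emph{friendly} if the following hold for $*\in\{s,u\}$, all $x\in\Lambda$ and all small $\rho$.
\begin{itemize}
\item[(F1)] $\mu^*(W^*_{2\rho}(x))\le K\mu^*(W^*_\rho(x))$.
\item[(F2)] For each $\nu$ there are $K_\nu,\alpha_\nu>0$ such that, if $P$ is a polynomial of degree at most $\nu$ in the exponential coordinates of the leaf at $x$ and $\sup_{W^*_\rho(x)}|P|=1$, then for all $\vep>0$
$$\mu^*\{z\in W^*_\rho(x):|P(z)|\le\vep\}\le K_\nu\vep^{\alpha_\nu}\mu^*(W^*_\rho(x)).$$
\end{itemize}

We say that $(f_j,\Lambda_j,\mu_j)$ \emph{converges} to $(f,\Lambda,\mu)$ if $f_j\to f$ in $C^\infty$, $\Lambda_j=h_j(\Lambda)$ is the hyperbolic continuation, and the potentials $\varphi_j\circ h_j$ converge uniformly to $\varphi$ and are bounded in some H\"older norm. Then $\mu_j\to\mu$ weakly. The sequence is \emph{uniformly friendly} if the constants in (F1) and (F2) do not depend on $j$.

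\begin{main}\label{B}
Let $(f_j,\Lambda_j,\mu_j)\to(f,\Lambda,\mu)$ be uniformly friendly, and let $A_j\to A$ in $C^\infty(M,\GL(d,\RR))$. Then
$$\lambda_i(f_j,\mu_j,A_j)\to\lambda_i(f,\mu,A)\quad\text{for every }1\le i\le d.$$
\end{main}

\begin{corollary}\label{modulus}
Fix a friendly system and a smooth $A$ with $\lambda_1(A)>\lambda_2(A)$. Let $a_0=4^{-2d-1}$. For all $B,B'$ in some $C^\infty$ neighborhood of $A$,
$$|\lambda_1(B)-\lambda_1(B')|\le C\,\big|\log\|B-B'\|_{C^0}\big|^{-a_0}.$$
\end{corollary}

\subsection*{Anosov diffeomorphisms}
A volume-preserving $C^\infty$ Anosov diffeomorphism of a connected manifold is mixing, and volume is the equilibrium state of $-\log|\det Df|_{E^u}|$. The leaf measures are comparable to leaf volume. Thus (F1) is clear, and (F2) is the Remez inequality in several variables \cite{BG}. All of this is uniform under perturbation, so Theorem~\ref{B} applies.

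To get Theorem~\ref{A}, write $TM\oplus N=M\times\RR^D$. Define a cocycle on $\RR^{2D}=T_xM\oplus(N_x\oplus\RR^D)$ as follows. On the first summand use $Df$. On the second use a small constant times the isomorphism
$$N_x\oplus\RR^D=N_x\oplus T_{fx}M\oplus N_{fx}\to N_x\oplus T_xM\oplus N_{fx}=\RR^D\oplus N_{fx}$$
induced by $Df^{-1}$. This cocycle depends continuously on $f$, and its top $\dim M$ exponents are those of $f$.

\subsection*{Surfaces and random products}
If $\dim M=2$, every convergent sequence is uniformly friendly. Indeed, choose $n$ such that $f^nW^u_\rho(x)$ has length of order one. Then $\mu^u(W^u_\rho(x))$ is comparable to the measure of the $n$-cylinder of $x$. It follows that
$$c\vep^{C}\le\mu^u(W^u_{\vep\rho}(x))/\mu^u(W^u_\rho(x))\le C\vep^{c}\quad\text{for }0<\vep<1.$$
This gives (F1). It also gives (F2), since $\{|P|\le\vep\}$ consists of at most $\nu$ intervals of relative length $O(\vep^{1/\nu})$.

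For a random product of $A_1,\dots,A_m$, take a horseshoe with $m$ legs, a Bernoulli measure, and a smooth cocycle equal to $A_i\oplus A_i$ near the $i$th leg. (Doubling makes the determinants positive.) Mixing Markov chains with a fixed set of allowed transitions are handled in the same way.

\subsection*{Reduction to a simple top exponent}
The sum $\Sigma_i=\lambda_1+\dots+\lambda_i$ is the top exponent of $\wedge^iA$, and it is simple when $\lambda_i>\lambda_{i+1}$. Suppose that convergence is known for simple top exponents. Then $\Sigma_i$ converges at all such indices, and trivially at $i=0,d$. Between these indices the limiting function $i\mapsto\Sigma_i$ is affine, and the approximating functions are concave. Together with upper semicontinuity, this gives convergence for every $i$.

So, after multiplying the cocycles by a constant, we may assume that the limit satisfies
$$\lambda_1=0\quad\text{and}\quad\lambda_2=-\gamma<0,$$
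and we must prove that $\liminf_j\lambda_1(f_j,\mu_j,A_j)\ge0$.

\part{Preliminaries and outline of the proof}

\section{A toolbox}

We usually omit the index $j$. The letters $C,c$ denote positive constants independent of $j$. The symbol $o(1)$ refers to $j\to\infty$ and is uniform in the points, times and boxes involved. A property holds \emph{typically} if it holds on a set of measure $1-o(1)$. Sets of measure zero are ignored.

Write $x_t=f^t(x)$ and $A_{s,t}(x)=A^{t-s}(x_s)$. The \emph{dual system} is the cocycle $x\mapsto A(x_{-1})^\top$ over $f^{-1}$. It satisfies the same hypotheses. So every statement below has a dual, with time reversed and with stable and unstable leaves exchanged.

\subsection{Coding}
Use an adapted metric, scaled so that local leaves and the bracket $[y,z]=W^u_{loc}(y)\cap W^s_{loc}(z)$ are defined up to scale $100$. Fix $\chi\in(0,1)$, $L\ge1$ and $\alpha\in(0,1/2)$ as follows.
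\begin{itemize}
\item $f$ contracts local stable leaves, and $f^{-1}$ local unstable leaves, by $e^{-\chi}$.
\item $e^L$ bounds $Df$, $\wedge^kA$, $\wedge^kA\otimes\wedge^lA$ and their inverses. In particular $\gamma\le L$.
\item The hyperbolic splitting and the bracket are $\alpha$-H\"older.
\end{itemize}
A \emph{box} is a set
$$Q(x;\rho,\rho')=\{[y,z]:y\in W^s_\rho(x)\cap\Lambda,\ z\in W^u_{\rho'}(x)\cap\Lambda\},\qquad x\in\Lambda.$$
Fixing $y$ gives an \emph{unstable fiber}, and fixing $z$ a \emph{stable fiber}. We call $Q(x,\rho)=Q(x;\rho,\rho)$ a box of radius $\rho$. The \emph{density} of a set in a box, or in a piece of a leaf, is its relative measure for $\mu$, or for the leaf measure.

Fix a Markov partition with plaques of diameter less than $1/10$, transported to $\Lambda_j$ by $h_j$. Let $\cF_I$ be the $\sigma$-algebra generated by the symbols at times in $I$. The atom of $\cF_{\le t}$ containing $x$ is the preimage of the unstable plaque of $x_t$. The $\cF_I$-\emph{saturation} of a set is the union of the atoms that meet it.

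We use the following standard facts \cite{Bow,KH,Le}. Their constants are uniform in $j$.
\begin{itemize}
\item The measure of an admissible concatenation of two words is comparable to the product of their measures. In particular,
\begin{equation}\label{qi}
\mu(X\cap Y)\le C\mu(X)\mu(Y)\quad\text{for }X\in\cF_{\le t+1},\ Y\in\cF_{\ge t}.
\end{equation}
\item On boxes, $\mu$ is comparable to $\mu^s\times\mu^u$. Holonomies distort the leaf measures by bounded factors. Plaques have leaf measure of order one. For $t\ge0$, the map $f^t$ has bounded $\mu^u$-distortion on $f^{-t}W^u_{10}(x_t)$.
\item Outside a set of measure $O(\rho^c)$, the set $W^u_\rho(x)\cap\Lambda$ lies in the plaque of $x$.
\end{itemize}

Put $C_0=\lceil20L/\chi\rceil$. If $n$ is large and $x,x'$ are in the same atom of $\cF_{[-C_0n,C_0n]}$, then
\begin{equation}\label{local}
\|A_{s,t}(x)-A_{s,t}(x')\|\le e^{-10Ln}\quad\text{for }0\le s\le t\le2n.
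\end{equation}

\begin{lemma}\label{maximal}
Let $X\subset\Lambda$ and $\delta>0$. The set of $x$ such that $f^t(X)$ has density at least $\delta$ in $W^u_2(x_t)$ for some $t\ge0$ has measure at most $C\mu(X)/\delta$. For each fixed $\rho$, the same bound holds for the set of $x$ such that $X$ has density at least $\delta$ in $W^u_\rho(x)$ or in $Q(x,\rho)$.
\end{lemma}

\begin{proof}
If $t\le t'$ and $f^{-t}W^u_2(x_t)$ meets $f^{-t'}W^u_2(x'_{t'})$, then the second set lies in $f^{-t}W^u_6(x_t)$, whose measure is comparable to that of the first. So the Vitali covering argument applies on each local leaf, and we integrate over the leaves. The second claim follows from (F1), Fubini's theorem and Markov's inequality.
\end{proof}

\begin{lemma}\label{count}
For each $\beta>0$ there is $\delta>0$ with the following property. Let $X_t\in\cF_{\le t+C_0q}$, for $t\in q\ZZ\cap[0,n]$, satisfy $\mu(X_t\mid\cF_{\le t-C_0q})\le\delta$. Then the set of points that belong to more than $\beta n/q$ of the $X_t$ has measure at most $Ce^{-n/q}$.
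\end{lemma}

\begin{proof}
Split the times into $2C_0$ classes modulo $2C_0q$. Any $i$ sets from one class have an intersection of measure at most $\delta^i$. So the measure in question is at most $2C_0\,2^{n/q+1}\delta^{\beta n/(2C_0q)}$.
\end{proof}

We also need an inequality for three matrices, the last of which may be a vector:
\begin{equation}\label{three}
\|PB\|\,\|BP'\|\le\|B\|\,\|PBP'\|+\|P\|\,\|{\wedge^2B}\|\,\|P'\|.
\end{equation}
Indeed, decomposing $w$ along $v$ and $v^\perp$ gives $|v||Pw|\le|w||Pv|+\|P\||v\wedge w|$. Apply this to $v=BP'v_0$ and $w=Bw_0$, where the unit vectors $v_0,w_0$ realize $\|BP'\|$ and $\|PB\|$.

\subsection{Polynomials on boxes}
On a box $Q(x,\rho)$ with $\rho=o(1)$ we use the chart $(y,z)\mapsto\exp_x(\rho y+\rho z)$, with $y$ and $z$ in the stable and unstable spaces at $x$. Identify the points of $W^s_\rho(x)$ and $W^u_\rho(x)$ with their rescaled exponential coordinates. By H\"older continuity of the splitting, each unstable fiber lies on a graph $y=g(z)$, $|z|\le2$, with
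\begin{equation}\label{flat}
\|D^lg\|\le C_l\,\rho^{\alpha l}\quad\text{for }l\ge1.
\end{equation}
The same holds for stable fibers. In particular, $[y,z]$ has coordinates $(y,z)+O(\rho^\alpha)$.

The \emph{norm} of a polynomial $\sigma(y,z)$ is its supremum over $|y|,|z|\le1$. Applying (F2) in $y$ and then in $z$, we see that for $\sigma$ of bounded degree and norm one,
\begin{equation}\label{remez}
\{|\sigma|\le\rho^\alpha\}\text{ has density }O(\rho^c)\text{ in }Q(x,\rho).
\end{equation}

Every set of density at least $1/4$ in $W^*_\rho(x)$ contains a \emph{grid of order $\nu$}. By this we mean a set on which interpolation by polynomials of degree at most $\nu$ is uniquely solvable, with bounded Lagrange polynomials. To find one, choose the points successively, using (F2) to keep the Vandermonde determinant bounded below. For a function $F$ on the rescaled ball of radius $2$, Taylor's formula gives
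\begin{equation}\label{interp}
\sup|F|\le C\max_{\text{grid}}|F|+C\sup\|D^{\nu+1}F\|.
\end{equation}
This remains true if the grid points are moved by $o(1)$.

Any subset of $\Lambda$ can be covered, with bounded overlap, by boxes of radius $\rho$ centered in it. We also fix, for each small $\rho$, a family of disjoint open \emph{cells} with the following properties. Each cell meets $\Lambda$ inside an associated box of radius $\rho$, and these boxes have bounded overlap. Every $x$ outside a set of measure $O(\rho)$ lies in a cell together with its $\rho^2$-neighborhood. To build the cells, take balls with random radii in $[c\rho,2c\rho]$ around a maximal $c\rho$-separated subset of $\Lambda$, and make them disjoint.

\subsection{Regeneration}
Fix a large integer $r$. From now on $C$ may depend on $r$. A \emph{field} is a Borel map $\xi$ from $M$ to a Euclidean space. A $k$-\emph{field} is a field of decomposable elements of $\wedge^k\RR^d$. Where it does not vanish we identify it with a $k$-plane, and $\|B|\xi\|$ is the norm of $B$ restricted to this plane. For vectors in a Euclidean space $V$, write $\xi\times\zeta$ for their product in $\wedge^2V$, and put $\angle(\xi,\zeta)=|\xi\times\zeta|/(|\xi||\zeta|)$.

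Let $\phi_x$ be the exponential map of the unstable leaf at $x$, and set
$$N^u_\rho(\xi,x)=\frac{\|\xi\circ\phi_x(\rho\,\cdot)\|_{C^r(\text{unit ball})}}{|\xi(x)|},\qquad N^u=N^u_1.$$
This is infinite if $\xi$ is not $C^r$ on $W^u_\rho(x)$ or if $\xi(x)=0$. We say that $\xi$ is $H$-\emph{tame} at $x$ if $N^u_{e^{-H}}(\xi,x)\le e^H$. In that case, at any point of $W^u(x)\cap\Lambda$ at distance $\delta\le ce^{-2H}$ from $x$, the field is $(H+C)$-tame and differs from $\xi(x)$ by at most $Ce^{2H}\delta|\xi(x)|$. The dual notions refer to stable leaves.

If $A$ acts on the values of $\xi$, the \emph{push-forward} is defined by $\xi_t(x_t)=A^t(x)\xi(x)$. Read in leaf charts, $f^{-t}$ has all its derivatives of orders $1,\dots,r$ bounded by $Ce^{-\chi t}$. This follows from the chain rule by induction on the order. Hence $A^t\circ f^{-t}$ has $C^r$ norm at most $Ce^{Lt}$ on local unstable leaves, and
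\begin{equation}\label{chain}
N^u_{\rho'}(\xi_t,x_t)\le Ce^{2Lt}N^u_\rho(\xi,x)\quad\text{if }\rho,\rho'\le1\text{ and }e^{-\chi t}\rho'\le\rho.
\end{equation}
For most points a much better bound holds. It is our substitute for holonomies.

\begin{lemma}\label{regen}
Let $r\ge r_0=\lceil100L/\chi\rceil$. There is $c_1\in(0,1)$, independent of $r$, such that for every field $\xi$ and all $t,H\ge0$,
$$\mu\big(\{x:\xi\text{ is }(\chi t/2)\text{-tame at }x,\ N^u(\xi_t,x_t)>e^H\}\bigm|\cF_{\le0}\big)\le Ce^{-c_1H}.$$
\end{lemma}

\begin{proof}
Let $\zeta$ be any field, $K$ be large, and $\rho^{r_0}\le e^{-K}$. We claim that in each plaque the set
$$\{x:N^u(\zeta,x)\le e^K,\ N^u_\rho(\zeta,x)>e^{K/4}\}$$
has measure at most $Ce^{-c_1K}$. Cover the plaque with bounded overlap by balls $W^u_\rho(z)$, and consider one that contains a point $x$ of this set. Let $P$ be the Taylor polynomial of degree $r_0-1$ of $\zeta\circ\phi_z(3\rho\,\cdot)$ at the origin. The remainder has $C^r$ norm at most $C\rho^{r_0}e^K|\zeta(x)|\le C|\zeta(x)|$. Therefore $|P(x)|\le C|\zeta(x)|$, while $\sup|P|\ge ce^{K/4}|\zeta(x)|$. Since $P$ depends only on the ball, the claim follows from (F2), with $c_1$ determined by $\alpha_{r_0}$.

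Now let $\xi$ be $(\chi t/2)$-tame at $x$. By \eqref{chain}, $N^u(\xi_s,x_s)\le Ce^{3Lt}$ for $t/2\le s\le t$. Put $H_i=2^iH$, and let $I$ be the first index with $e^{H_I}\ge Ce^{3Lt}$. We may assume that $H$ is large and $I\ge1$. Then $t$ is large and $H_I\le7Lt$. Let
$$q_i=\lceil H_i/(100L)\rceil,\qquad t_i=t-(q_1+\dots+q_i).$$
Then $t_I\ge t/2$, so the bound $N^u(\xi_{t_i},x_{t_i})\le e^{H_i}$ holds for $i=I$.

Suppose it holds for some $i\ge1$. Apply the claim with $K=H_i$ and $\rho=e^{-\chi q_i}$, and then apply \eqref{chain}. Outside a set of conditional measure $Ce^{-c_1H_i}$, we get
$$N^u(\xi_{t_{i-1}},x_{t_{i-1}})\le Ce^{2Lq_i+H_i/4}\le e^{H_{i-1}}.$$
Summing over $i$ finishes the proof.
\end{proof}

\subsection{Auxiliary polynomials}
The next lemma turns regularity along the two laminations into joint regularity.

\begin{lemma}\label{aux}
There is $\kappa>0$, depending only on $\alpha$, $d$ and $\dim M$, with the following property. Fix $\nu$ with $2\nu<r$. Let $Q$ be a box of radius $\rho=o(1)$, and let $Z\subset Q$ have density $1-o(1)$. Let $\xi$ be a field with values in $\RR^D$, $2\le D\le2^d$, and let $\Phi$ be a field of linear maps defined on $\RR^D$. Assume that on $Z$
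$$N^u(\xi,\cdot)\le\Theta,\qquad N^s(\Phi,\cdot)\le\Theta,\qquad|\Phi\xi|\le\rho^{\kappa\nu}|\Phi||\xi|.$$
Then there is an $\RR^D$-valued polynomial $\sigma$ of degree at most $2\nu$ and norm one such that the following hold, with $\vep=C\Theta^4\rho^{\kappa\nu}$.
\begin{enumerate}
\item $|\Phi\sigma|\le\vep|\Phi|$ on a subset of $Q$ of density $1-o(1)$.
\item Suppose that $\Phi=\zeta\times(\cdot)$ for a field $\zeta$. Then $|\sigma\times\xi|\le\vep|\xi|$ at every point of $Q$ where $N^u(\xi,\cdot)\le\Theta$ and whose unstable fiber meets $Z$ with density at least $1/2$. The same holds for $\zeta$, $N^s$ and stable fibers.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\vartheta\in(0,1)$ with $(1+\vartheta)^{\dim M}(1-2^{-d})<1$. Put $\kappa=\alpha\vartheta$ and $\nu'=\lfloor(1+\vartheta)\nu\rfloor$. Choose grids $\{y_i\}$ and $\{z_l\}$ of order $\nu'$ such that $Z$ has density $1-o(1)$ in the unstable fiber of each $y_i$.

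We look for $\sigma$ of degree at most $\nu$ in $y$ and at most $\nu$ in $z$, with $\sigma\times\xi=0$ at every point $[y_i,z_l]$. Each point imposes at most $D-1$ linear conditions. The ratio of conditions to unknowns is thus at most $(1-1/D)(\nu'/\nu)^{\dim M}<1$. So there is a solution of norm one.

Restrict $\sigma\times\xi$ to the graph of an unstable fiber, and differentiate $\nu'+1$ times. At most $\nu$ derivatives can fall on the monomials in $z$. Each of the others gains a factor $\rho^\alpha$, by \eqref{flat} or by rescaling. Therefore
\begin{equation}\label{highder}
\|D^{\nu'+1}(\sigma\times\xi)\|\le C\rho^{\kappa\nu}\|\xi\|,
\end{equation}
where $\|\xi\|$ is the unscaled $C^r$ norm on the graph. Note that $\|\xi\|\le C\Theta|\xi(x)|$ at every point $x$ of the fiber with $N^u(\xi,x)\le\Theta$. The same estimates hold for $\Phi\sigma$ on stable fibers.

By \eqref{interp} and \eqref{highder}, $|\sigma\times\xi|\le C\Theta\rho^{\kappa\nu}|\xi|$ at the points of $Z$ on the fibers of the $y_i$. At those points $|\Phi\sigma|\le C\Theta\rho^{\kappa\nu}|\Phi|$. For a set of $z$ of density $1-o(1)$, all the points $[y_i,z]$ belong to $Z$. Interpolating on the stable fiber of such a $z$, we get $|\Phi\sigma|\le C\Theta^2\rho^{\kappa\nu}|\Phi|$ at all its points in $Z$. This proves (1).

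In the setting of (2), it follows that $|\sigma\times\xi|\le C\Theta^2\rho^{\kappa\nu}|\xi|$ at those same points. They have density at least $1/4$ in any unstable fiber in which $Z$ has density at least $1/2$. Interpolating on that fiber gives the claim for $\xi$, with $\Theta^3$. Such fibers have density $1-o(1)$, so one more interpolation gives the claim for $\zeta$.
\end{proof}

\begin{lemma}\label{glue}
Assign to the box of each cell of size $\rho=o(1)$ a $\wedge^k\RR^d$-valued polynomial of bounded degree and norm one. Let $\sigma$ be the field that equals this polynomial on the cell. There is a $k$-field $\hat\sigma$ such that the following hold for $x$ outside a set of measure $O(\rho^c)$.
\begin{enumerate}
\item $|\sigma(x)|\ge\rho^\alpha$, and $\sigma$ is $2|\log\rho|$-tame at $x$ along both leaves.
\item If $\angle(\sigma(x),\xi)\le\delta=o(1)$ for some decomposable $\xi$, then $\angle(\hat\sigma(x),\xi)\le C\delta$, and $\hat\sigma$ is $2|\log\rho|$-tame at $x$ along both leaves.
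\end{enumerate}
\end{lemma}

\begin{proof}
Use \eqref{remez}, and discard the points whose $\rho^2$-neighborhood is not inside a cell. On that neighborhood, the rescaled derivatives of $\sigma/|\sigma(x)|$ are $O(\rho^{1-\alpha})$. Let $\hat\sigma$ be the nearest-point projection of $\sigma/|\sigma|$ to the manifold of unit decomposable vectors, wherever $\sigma/|\sigma|$ lies in a fixed tubular neighborhood of it. Set $\hat\sigma=0$ elsewhere.
\end{proof}

\section{Outline of the proof}

\subsection{Main doubling statement}
Let $S_j(n)=\int\log\|A_j^n\|\,d\mu_j$, and recall that $a_0=4^{-2d-1}$.

\begin{theorem}\label{doubling}
Suppose that $T_j\to\infty$ and $\liminf_jS_j(T_j)/T_j\ge0$. Then, for infinitely many $j$, the number $T=T_j$ satisfies
\begin{equation}\label{double}
S_j(2T)\ge2S_j(T)-T^{1-a_0}.
\end{equation}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{B} and Corollary~\ref{modulus}]
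There are $\vep>0$, $j_0$ and $T_0$ such that \eqref{double} holds whenever $j\ge j_0$, $T\ge T_0$ and $S_j(T)\ge-\vep T$. Otherwise some subsequence would contradict Theorem~\ref{doubling}.

Given $0<\vep'<\vep$, choose $T_*\ge T_0$ with $\sum_{i\ge0}(2^iT_*)^{-a_0}\le\vep'/2$. For large $j$ we have $S_j(T_*)\ge-\vep'T_*/2$. By induction, $S_j(T)\ge-\vep'T$ and \eqref{double} hold for all $T=2^iT_*$. Hence $\lambda_1(f_j,\mu_j,A_j)\ge-\vep'$, which proves Theorem~\ref{B}.

For a fixed base, the same argument gives a $C^\infty$ neighborhood of $A$ in which
$$0\le\frac1T\int\log\|B^T\|\,d\mu-\lambda_1(B)\le CT^{-a_0}\quad\text{for all }T=2^iT_*.$$
The integral is $Te^{2LT}$-Lipschitz in $B$ for the $C^0$ norm. Take the largest such $T$ with $e^{4LT}\|B-B'\|_{C^0}\le1$ to obtain the corollary.
\end{proof}

\subsection{Strategy}
The rest of the paper proves Theorem~\ref{doubling}. We will work with scales
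$$\ell\approx T^{1-7a/2}\ \ll\ J\approx T^{1-3a}\ \ll\ m\approx T^{1-a}\ \ll\ T$$
for a suitable $a>0$.

In Sections~\ref{s_slow} and~\ref{s_inv} we construct a maximal field $E$ of slowly growing planes that is smooth along unstable leaves, and a dual field $U$. Both are almost invariant for time $m$. By maximality, vectors grow at nearly the top rate modulo $E$, already at scale $\ell$. Growth can be lost only if $U$ is thrown into $E$.

In Section~\ref{s_def} we show that a window of length $J$ almost always contains an instant with no past defect before it and no future defect after it. The exceptional probability is about $(J/m)^2$, which is much less than $J/T$. Kifer's example \cite{Ki}, where one rare matrix exchanges two axes, shows that a single instant could in principle do the damage. In Section~\ref{s_trans} we prove that this cannot happen here. Section~\ref{s_growth} deduces growth across the window and joins the windows together.

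\subsection{Constants}
Put $C_1=40L^2/\chi$. Fix $\tau\le\gamma/(500C_0C_1^2)$ such that $1/\tau$ is a positive integer, and let
$$\theta=\tau/(8L),\qquad\theta_1=\chi\theta/4,\qquad\theta_2=\theta_1/4.$$
We will require $r$ to be large on finitely many occasions. Each requirement involves only $L,\chi,\alpha,\gamma,d,\dim M$ and the friendliness constants. So $r$ may be fixed at the outset.

\part{The equator at a finite scale}

\section{Slow fields}\label{s_slow}

\subsection{Typical blocks}

\begin{lemma}\label{upper}
For each $\vep>0$ there are $C,c$ such that, for large $j$ and all $n$,
$$\mu\big\{\|A^n\|>e^{\vep n}\ \text{ or }\ \|{\wedge^2A^n}\|>e^{(\vep-\gamma)n}\big\}\le Ce^{-cn}.$$
If $n\to\infty$ and $n=o(T)$, then $\log\|A^n\|=o(n)$ typically.
\end{lemma}

\begin{proof}
For the limit system, the set above with $(\vep/4,q)$ in place of $(\vep,n)$ has arbitrarily small measure if $q$ is large. Fix such a $q$. By \eqref{local}, for large $j$ the set with parameters $(\vep/2,q)$ lies in an $\cF_{[-C_0q,C_0q]}$-measurable set of small measure. The first claim now follows from Lemma~\ref{count} with $\beta=\vep/(8L)$, together with \eqref{qi} and submultiplicativity.

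Next, $S(T)\le\lfloor T/n\rfloor S(n)+Ln$ gives $S(n)\ge-o(n)$. Together with the upper bound, this yields the second claim.
\end{proof}

\begin{lemma}\label{localize}
Let $q\to\infty$, $q=o(n)$ and $n=o(T)$. There is a set $G(n,q)\in\cF_{[-C_0n,C_0n]}$ of measure $1-o(1)$ with the following property. For each $x\in G(n,q)$ and all but $o(n/q)$ of the times $t\in q\ZZ\cap[0,\theta n]$, every vector $v$ satisfies
$$|A^n(x)v|\le e^{-\tau n}|v|\quad\Longrightarrow\quad|A^{t+q}(x)v|\le e^{-2\gamma q/3}|A^t(x)v|.$$
\end{lemma}

\begin{proof}
Typically $\|A^n\|\ge e^{-o(n)}$, and all but $o(n/q)$ of the blocks $B=A_{t,t+q}$, $t\in q\ZZ\cap[0,n-q]$, satisfy $\|B\|\le e^{o(q)}$ and $\|{\wedge^2B}\|\le e^{-\gamma q+o(q)}$. Let $G(n,q)$ be the saturation of this event. By \eqref{local}, the same bounds hold on it.

Write $P=A_{t+q,n}$. The numbers $\log(\|PB\|/\|P\|)$ are at most $\log\|B\|$, and their sum over $t$ telescopes to at least $-o(n)$. So $\|PB\|\ge e^{-o(q)}\|P\|$ for all but $o(n/q)$ blocks.

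Let $t\le\theta n$ and $v_t=A^tv$. Then $|PBv_t|\le e^{-\tau n+L\theta n}|v_t|$ and $\|PB\|\ge e^{-o(n)-L\theta n}$. For the remaining blocks, \eqref{three} gives
$$|Bv_t|\le\big(e^{-\tau n/2}\|B\|+e^{-\gamma q+o(q)}\big)|v_t|\le e^{-2\gamma q/3}|v_t|.\qedhere$$
\end{proof}

\subsection{Descent}
Given a sequence of scales $q=q_j$, say that $k$ is \emph{realized at scale $q$} if there are $k$-fields $\xi=\xi_j$ such that typically
$$N^u(\xi,x)\le T\quad\text{and}\quad\|A^q(x)|\xi(x)\|\le e^{-\gamma q/2}.$$
The value $k=0$ is always realized. By Lemma~\ref{upper}, $k=d$ is not, if $q\to\infty$ and $q=o(T)$.

For a $k$-field $\xi$, put
$$X(\xi,n,q)=\{x\in G(n,q):\xi\text{ is }\theta_1n\text{-tame at }x,\ \|A^n(x)|\xi(x)\|\le e^{-\tau n}\}.$$
The next result says that weak slowness on part of a single plaque produces strong slowness typically, at any much smaller scale.

\begin{proposition}\label{descent}
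Let $\sqrt T\le q=o(n)$ and $n=o(T)$. Suppose that for each $j$ there are a $k$-field $\xi$ and an unstable plaque in which $X(\xi,n,q)$ has conditional measure at least $\delta$, where $\delta>0$ is fixed. Then $k$ is realized at scale $q$.
\end{proposition}

\begin{proof}
Let $\mu'$ be the conditional measure on the plaque, and $X=X(\xi,n,q)$. For $t\in q\ZZ\cap[\theta n/2,\theta n]$, let $Y_t$ be the set of points $x$ of the plaque with
$$N^u(\xi_t,x_t)\le T\quad\text{and}\quad\|A^q(x_t)|\xi_t(x_t)\|\le e^{-2\gamma q/3}.$$
Let $\tilde Y_t$ be its $\cF_{\le t+C_0q}$-saturation. By Lemmas~\ref{regen} and~\ref{localize}, $\mu'(X\setminus\tilde Y_t)=o(1)$ on average over $t$.

Consider the martingale $g_s=\mu'(X\mid\cF_{\le s})$. Its increments are orthogonal, so $\|g_{t+C_0q}-g_{t-C_0q}\|_2^2=O(q/n)$ on average over $t$. Hence there is $t$ for which the integral of $g_{t-C_0q}$ over the complement of $\tilde Y_t$ is $o(1)$. The integral of $g_{t-C_0q}$ over the whole plaque is at least $\delta$. So there is an atom $\Pi$ of $\cF_{\le t-C_0q}$ in which $\tilde Y_t$ has conditional measure $1-o(1)$.

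Let $p$ be a mixing time of the coding. Given $x\in\Lambda$, define $\tilde x\in f^t(\Pi)$ by keeping the symbols of $x$ from time $-C_0q+p$ on, and joining them to the past of $f^t(\Pi)$ by a word that depends only on the first symbol kept. By the concatenation property, $\tilde x\in f^t(\tilde Y_t)$ typically. Moreover $\dist(x,\tilde x)\le Ce^{-20Lq}$, and $x\mapsto\tilde x$ sends plaques into plaques.

For typical $x$, the set $W^u_{2/T}(x)\cap\Lambda$ lies in the plaque of $x$. For such $x$, define $\xi'$ on $W^u_{1/T}(x)$ as $\xi_t$ composed with the nearest-point projection to the local unstable leaf of $\tilde x$. This definition is consistent. Typically $\xi'$ is $(\log T+C)$-tame. Comparison with a nearby point of $f^t(Y_t)$, as in \eqref{local}, gives $\|A^q|\xi'\|\le2e^{-2\gamma q/3}$ typically.

Finally, push $\xi'$ forward by $s=\lceil\log^2T\rceil$ steps. By Lemma~\ref{regen}, $N^u(\xi'_s,\cdot)\le T$ typically. Since $A^q(x_s)A^s(x)=A^s(x_q)A^q(x)$, the bound on $\|A^q|\xi'\|$ worsens by at most $e^{2Ls}$. Thus $\xi'_s$ realizes $k$.
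\end{proof}

\subsection{Choice of the scales}
Let $n_i=\lfloor T^{1-4^{-i}}\rfloor$ for $1\le i\le2d$. Let $k_i$ be the largest number realized at scale $n_i$, and let $k_i'$ be the corresponding number for the dual system. Pass to a subsequence of $j$ along which $\sum(k_i+k_i')$ is as large as possible. Then no further subsequence increases any of these numbers.

By Proposition~\ref{descent}, $k_i$ and $k_i'$ are non-increasing in $i$. They lie in $[0,d-1]$. So there is $i<2d$ with $k_i=k_{i+1}$ and $k_i'=k_{i+1}'$. Fix it, and put
$$k=k_i,\quad a=4^{-i-1},\quad n=n_{i+1},\quad\ell=\lfloor T^{1-7a/2}\rfloor,\quad m=2\lfloor\theta_2n/(100L)\rfloor.$$
Note that $n_i=o(\ell)$ and $a/2>a_0$. Since $k+1$ is not realized at scale $n_i$ along any subsequence, Proposition~\ref{descent} gives the following form of irreducibility.

\begin{corollary}\label{irred}
Uniformly over all $(k+1)$-fields $\xi$ and all unstable plaques, the sets $X(\xi,n,n_i)$ and $X(\xi,\ell,n_i)$ have conditional measure $o(1)$.
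\end{corollary}

\section{Almost invariant fields}\label{s_inv}

Let $E$ be a field realizing $k$ at scale $n$. Let $U$ be the Hodge dual of the corresponding field for the dual system. Thus $\dim U\ge1$, and $U^\perp$ is slow under transposed products. Duality exchanges $(E,U)$ with $(U^\perp,E^\perp)$.

We write $\iota_\omega\sigma\in\RR^d$ for the contraction of $\sigma\in\wedge^l\RR^d$ with an element $\omega$ of the standard basis of $\wedge^{l-1}\RR^d$. If $k=0$, all the $0$-fields below are taken to be the constant $1$, and the statements comparing them are trivial.

\begin{lemma}\label{unique}
Let $\sigma$ be a field with values in $\wedge^k\RR^d$. Suppose that typically $\sigma$ is $\theta_2n$-tame and $|A^n\iota_\omega\sigma|\le e^{-\gamma n/4}|\sigma|$ for all $\omega$. Then $\angle(\sigma,E)\le e^{-\theta_2n}$ typically.
\end{lemma}

\begin{proof}
Expanding $\sigma$ in an orthonormal basis adapted to $E$ shows that
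$$\max_\omega|\iota_\omega\sigma\wedge E|\ge c\,\angle(\sigma,E)\,|\sigma||E|.$$
Consider a typical point at which $\angle(\sigma,E)>e^{-\theta_2n}$, and a maximizing $\omega$. The $(k+1)$-field $\iota_\omega\sigma\wedge E$ is $\theta_1n$-tame there. Any unit vector in its plane is a combination of $\iota_\omega\sigma/|\sigma|$ and a unit vector of $E$, with coefficients $O(e^{\theta_2n})$. So $A^n$ has norm at most $e^{-\tau n}$ on this plane. By Corollary~\ref{irred}, such points form a set of measure $o(1)$.
\end{proof}

Let $\Gamma(U,E)$ be the tensor $(\iota_\omega U\wedge E)_\omega$. It is bilinear and $\GL(d)$-equivariant. Denoting orthogonal projections by $\pi$, we have
$$\Delta(U,E):=\frac{|\Gamma(U,E)|}{|U||E|}\asymp\|\pi_{E^\perp}\pi_U\|.$$

\begin{lemma}\label{props}
Each of the following holds typically.
\begin{enumerate}
\item $\angle(E_t,E)\le e^{-50Lm}$, for any given $0\le t\le2m$.
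\item $\|A^q|E\|\le2e^{-2\gamma q/3}$, for any given $q\to\infty$ with $q=o(n)$.
\item $\Delta(U,E)\ge T^{-1/2}$.
\item $\angle(\hat E,E)\le Ce^{-50Lm}$, for a $k$-field $\hat E$ that is typically $(\chi m/15)$-tame along both leaves.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By \eqref{chain}, $E_t$ is typically $\theta_2n$-tame. Also $\|A^n|E_t\|\le e^{2Lt-\gamma n/2}$ typically. Apply Lemma~\ref{unique}, noting that $\theta_2n\ge50Lm$.

(2) By Lemma~\ref{localize}, there is $t\le m$ such that $\|A^q|E_t\|\le e^{-2\gamma q/3}$ typically. Now use (1).

(3) Take $q=\lfloor\log T\rfloor$, $B=A_{-q,0}$ and $B'=A_{0,q}$. By (2) and its dual, typically
$$\|B'B\|\le\|B'\|\,\|\pi_{E^\perp}\pi_U\|\,\|B\|+2e^{-2\gamma q/3}(\|B\|+\|B'\|).$$
By Lemma~\ref{upper}, the norms of $B$, $B'$ and $B'B$ are typically $e^{o(q)}$.

(4) Define $\Phi(x)\sigma=(A^n(x)\iota_\omega\sigma)_\omega$. The field $(A^n)^\top$ is the push-forward of a constant field under the dual system. By Lemma~\ref{regen}, $N^s(\Phi,\cdot)\le T$ typically. Also $|\Phi|=e^{o(n)}$ and $|\Phi E|\le e^{-2\gamma n/5}|\Phi||E|$ typically.

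Let $\rho=e^{-\chi m/30}$, and fix $\nu$ with $e^{-2\gamma n/5}\le\rho^{\kappa\nu}\le e^{-\gamma n/3}$. Lemma~\ref{aux}(1) applies on the boxes of all cells of size $\rho$, except for cells of total measure $o(1)$. By Lemma~\ref{glue}, the resulting field $\sigma$ satisfies the hypotheses of Lemma~\ref{unique}. Take $\hat E=\hat\sigma$.
\end{proof}

Define $\hat U$ dually. For $|t|\le m/2$, define fields by transport from the times $-m$ and $m$:
$$E_t^\pm(x_t)=A_{\pm m,t}(x)\hat E(x_{\pm m}),\qquad U_t^\pm(x_t)=A_{\pm m,t}(x)\hat U(x_{\pm m}).$$
Put $\Gamma_t^\pm=\Gamma(U_t^\pm,E_t^\pm)$ and $\Delta_t^\pm=\Delta(U_t^\pm,E_t^\pm)$. Along an orbit, a field with subscript $t$ is always evaluated at $x_t$.

Call $x$ \emph{$K$-regular} if, for all $|t|\le m/2$, the fields $E_t^-,U_t^-,\Gamma_t^-$ have $N^u\le K$ at $x_t$, and the fields $E_t^+,U_t^+,\Gamma_t^+$ have $N^s\le K$ at $x_t$. Put
$$\Theta=T^{10/c_1},$$
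and say \emph{regular} for $\Theta$-regular.

\begin{proposition}\label{structure}
There are sets $\cA^-\in\cF_{\le-m/2}$ and $\cA^+\in\cF_{\ge m/2}$ of measure $1-o(1)$, and a set $\cB$ of measure $o(1)$, with the following properties.
\begin{enumerate}
\item For each $b>0$, the points of $\cA^-\cap\cA^+$ that are not $T^{(b+1)/c_1}$-regular have measure $O(T^{-b})$.
\item Every $x\notin\cB$ is regular, and $\angle(E_t^-,E_t^+)$ and $\angle(U_t^-,U_t^+)$ are at most $e^{-m}$ for all $|t|\le m/2$.
\item For any given $t$, typically $\Delta_t^+\ge1/T$ and
$$\|A_{t,t+\ell}|E_t^-\|\le e^{-3\gamma\ell/5},\qquad\|A_{t-\ell,t}^\top|(U_t^+)^\perp\|\le e^{-3\gamma\ell/5}.$$
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma~\ref{props}, the fields $\hat E$, $\hat U$ and $\Gamma(\hat U,\hat E)$ are typically $(\chi m/10)$-tame at $x_{-m}$. Let $\cA^-$ be the $\cF_{\le-m/2}$-saturation of this event. On $\cA^-$ the three fields are $(\chi m/4)$-tame at $x_{-m}$. Define $\cA^+$ dually. Then (1) follows from Lemma~\ref{regen}.

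Transport for a time at most $2m$ multiplies angles by at most $e^{4Lm}$. By Lemma~\ref{props}, typically
$$\angle\big(A_{-m,m}\hat E(x_{-m}),\hat E(x_m)\big)\le e^{-40Lm},$$
and likewise for $\hat U$. Let $\cB$ consist of the points where this fails and the points that are not regular. This gives (2).

Similarly, for any given $t$, the fields $E_t^\pm$ and $U_t^\pm$ are typically within $e^{-40Lm}$ of $E$ and $U$. So (3) follows from Lemma~\ref{props} and its dual.
\end{proof}

\part{Crossing a defect}

\section{Defects}\label{s_def}

\subsection{The window}
Put $J_1=\lfloor\tau T^{1-3a}\rfloor$ and $J=J_1/\tau$. Let $\beta=\max\{\mu(\cB)^{1/2},1/T\}$, and define
$$O_t^-=\Big\{\sup_{s\le t}\mu(\cB\mid\cF_{\le s})>\beta\Big\},\qquad O_t^+=\Big\{\sup_{s\ge t}\mu(\cB\mid\cF_{\ge s})>\beta\Big\}.$$
These sets are monotone in $t$. By Doob's inequality they have measure at most $\beta$. So there is an interval of length $3J$ in $[-m/2,m/2]$ across which both change by measure $O(J/m)$. Shift the origin of time so that this interval is $[-J,2J]$. Then
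$$\cN^-=O^-_{2J}\setminus O^-_{-J}\quad\text{and}\quad\cN^+=O^+_{-J}\setminus O^+_{2J}$$
have measure $O(T^{-2a})$. Moreover $\cA^-\in\cF_{\le-J}$ and $\cA^+\in\cF_{\ge2J}$.

Let $\rho_0=T^{-b_0}$, where $b_0\in(0,1)$ is so small that a leaf ball or box of radius $\rho_0\rho$ has at least $T^{-a/8}$ times the measure of the concentric one of radius $10\rho$, for all $\rho\le1$. This is possible by (F1). Let $\rho_1=e^{-\chi J_1/4}$.

We say that $x$ has a \emph{past defect at time} $t\in[0,J]$ if some $x'$ in the $\cF_{\le t}$-atom of $x$ satisfies one of the following.
\begin{itemize}
\item $f^t(\cN^-)$ has density at least $T^{-a/4}$ in $W^u_1(x'_t)$.
\item $s=t-J_1$ is a non-negative multiple of $J_1$, and $f^s(\cN^-)$ has density at least $T^{-a/4}$ in $W^u_{\rho_1/\rho_0}(x'_s)$ or in $Q(x'_s,\rho_1/\rho_0)$.
\end{itemize}
This event belongs to $\cF_{\le t}$. \emph{Future defects} are defined dually, using $\cN^+$, stable leaves and $s=t+J_1\le J$. They belong to $\cF_{\ge t}$.

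If $x$ has a past defect, then the same density condition holds at $x$ itself, with twice the radius and up to a constant factor. By Lemma~\ref{maximal},
\begin{equation}\label{onedefect}
\mu\{x\text{ has a past defect in }[0,J]\}=O(T^{-7a/4}).
\end{equation}
The same bound holds for future defects.

Let $\cO^-\in\cF_{\le0}$ be the set of points that lie in $O^-_{-J}$, or lie outside $\cA^-$, or have a past defect at time $0$. Define $\cO^+\in\cF_{\ge J}$ dually. Both sets have measure $o(1)$. We call $x$ \emph{clean at} $t_0\in[0,J]$ if:
\begin{itemize}
\item $x$ is regular and $x\notin\cO^-\cup\cO^+$;
\item $W^u_{10}(x)\cap\Lambda$ lies in the $\cF_{\le-J}$-atom of $x$, and dually at time $J$;
\item $x$ has no past defect in $[0,t_0]$ and no future defect in $[t_0,J]$.
\end{itemize}

\begin{lemma}\label{two}
The points outside $\cO^-\cup\cO^+$ that are not clean at any time have measure $O(T^{-7a/2})$.
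\end{lemma}

\begin{proof}
Outside $\cO^-\cup\cO^+$, the first two conditions fail on a set of measure $O(T^{-9})$. Let $t^-$ be the time of the first past defect, and $t^+$ that of the last future defect. Then $t^->0$ and $t^+<J$. The third condition holds for some $t_0$ unless both defects exist and $t^-\le t^++1$.

Now $\{t^-=s\}\in\cF_{\le s}$ and $\{t^+=t\}\in\cF_{\ge t}$. Sum \eqref{qi} over the pairs $s\le t+1$, and use \eqref{onedefect}.
\end{proof}

\subsection{Density of the bad set}

\begin{lemma}\label{density}
The set $f^t(\cB)$ has density $o(1)$ in each of the following.
\begin{enumerate}
\item Every box of radius $\rho_0$, if $-J/2\le t\le3J/2$.
\item The ball $W^u_{\rho_0}(x_t)$ and the unstable plaque of $x_t$, if $x$ is clean at $t$.
\item Any box of radius $\rho_1$ containing $x_t$, and the unstable fiber of $x_t$ in it, if $x$ is clean at $t_0$ and $t\in J_1\ZZ\cap[0,t_0-J_1]$.
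\end{enumerate}
Moreover, if $x$ is clean at $t_0$ then $x\notin O^-_{t_0}$. The dual statements hold too.
\end{lemma}

\begin{proof}
Pull the set in question back to time $0$, and call it $Y$. We have
$$\cB\subset(\cB\setminus O^-_{2J})\cup\cN^-\cup O^-_{-J}.$$
The $\cF_{\le2J}$-saturation of $Y$ has measure comparable to that of $Y$. So the first set has density $O(\beta)$.

The set $\cN^-$ has density $O(T^{-a/8})$. In case (1) this is because $\mu(\cN^-)=O(T^{-2a})$. In the other cases it follows from the absence of defects and the choice of $\rho_0$.

If $Y$ lies in a leaf, it is contained in the $\cF_{\le-J}$-atom of $x$, and so it misses $O^-_{-J}$. If $Y$ comes from a box, its $\cF_{\ge-J}$-saturation has comparable measure. Then $O^-_{-J}$ has density $O(\beta)$, by \eqref{qi}.

Finally, if $x\in O^-_{t_0}\setminus O^-_{-J}$, then the whole $\cF_{\le t_0}$-atom of $x$ lies in $\cN^-$. This is a past defect at time $t_0$.
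\end{proof}

\section{Transversality}\label{s_trans}

\subsection{Passing to smaller boxes}
Lemma~\ref{density}(1) applies to boxes that are too large to be rare. A smaller box may well lie inside $f^t(\cB)$. Nevertheless, $E^-$ and $E^+$ agree on most of it, to any polynomial precision.

\begin{proposition}\label{small}
Given $b,K>0$, there is $r(b,K)$ such that the following holds if $r\ge r(b,K)$. For every $t$ within distance $o(J)$ of $[0,J]$, the set $\{\angle(E_t^-,E_t^+)>T^{-K}\}$ has density $o(1)$ in every box of radius $T^{-b}$.
\end{proposition}

\begin{proof}
The statement holds for $b=b_0$ and all $K$, by Lemma~\ref{density}(1). By covering, it passes to smaller values of $b$. Assume it holds for some $b$ and all $K$. We prove it for $(1+\chi\kappa')b$ and all $K$, where $\kappa'>0$ is fixed.

Put $\rho=T^{-b}$, $s=\lceil\kappa'|\log\rho|\rceil$, $R=e^{Ls}\rho$ and $\rho'=e^{-\chi s}\rho$. Choose $\kappa'$, depending only on $L,\chi,\alpha,\kappa$, so small that
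$$R\le\rho^{1/2},\qquad R^{1+\alpha}\le\rho',\qquad(\rho'/R)^2\ge R^{\kappa/2}.$$
Fix $x\in\Lambda$ and $\nu$, and let $Y=\{\angle(E_t^-,E_t^+)>R^{\kappa\nu}\}$. By hypothesis, $Y$ has density $o(1)$ in $Q(x,R)$.

We claim that the same holds in the strip $Q(x;\rho',R)$. Cover its preimage under $f^s$, with bounded overlap, by boxes of radius $\rho$ centered in that preimage. Angles change by a bounded power of $T$ in $s$ steps. So $f^{-s}(Y)$ has density $o(1)$ in each of these boxes, by the hypothesis at time $t-s$. The image of each box lies in some $Q(z;\rho',R)$ with $z$ in the strip. By \eqref{flat} and $R^{1+\alpha}\le\rho'$, it lies in $Q(x;C\rho',CR)$. The claim follows from (F1). Using time $t+s$, we get the same for the strip $Q(x;R,\rho')$.

Choose $b'$ with $T^{-b'}=o(\mu(Q(x,\rho')))$, and put $\Theta'=T^{(b'+1)/c_1}$. This depends on neither $\nu$ nor $r$. Let $Z$ be the set of points of $Q(x,R)\setminus Y$ that are $f^t$-images of $\Theta'$-regular points. By \eqref{qi}, the sets $f^t(\cA^\pm)$ have density $1-o(1)$ in the box and in both strips. By Proposition~\ref{structure}(1), so does $Z$.

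Apply Lemma~\ref{aux}(2) on $Q(x,R)$, with $\xi=E_t^-$ and $\zeta=E_t^+$. Outside a subset of density $o(1)$, the points of $Q(x,\rho')$ are images of $\Theta'$-regular points, and both of their fibers meet $Z$ with density at least $1/2$. At these points
$$|\sigma\times E_t^\pm|\le C\Theta'^4R^{\kappa\nu}|E_t^\pm|.$$
The norm of $\sigma$ relative to $Q(x,\rho')$ is at least $c(\rho'/R)^{2\nu}\ge cR^{\kappa\nu/2}$. By \eqref{remez}, $|\sigma|\ge c\rho'R^{\kappa\nu/2}$ with density $1-o(1)$ in that box. Hence, with density $1-o(1)$,
$$\angle(E_t^-,E_t^+)\le C\Theta'^4R^{\kappa\nu/2}/\rho'.$$
This is less than $T^{-K}$ if $\nu$ is large. Any given $b$ is reached in finitely many steps, so only finitely many degrees $\nu$ are used.
\end{proof}

\subsection{An isolated defect is harmless}

\begin{proposition}\label{trans}
Outside a set of measure $O(T^{-5})$, if $x$ is clean at $t$ then
$$\|\pi_{(E_t^+)^\perp}\,\pi_{U_t^-}\|\ge\Theta^{-8}.$$
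\end{proposition}

\begin{proof}
We transport all sets by $f^t$, drop the subscript $t$, and write $x$ for $x_t$. It suffices to prove that
\begin{equation}\label{twoclaims}
\Delta^-(x)\ge\Theta^{-7}/2\quad\text{and}\quad\angle(E^-(x),E^+(x))\le C\Theta^{-9}.
\end{equation}

\emph{First inequality.} If $z,z'$ are regular points of one unstable plaque, then $\Delta^-(z)\ge\Theta^{-3}\Delta^-(z')$, by the definition of $N^u$. The same holds for $\Delta^+$ on stable plaques.

Consider the union of the stable plaques that contain a regular point with $\Delta^+\ge1/T$. It has measure $1-o(1)$, by Proposition~\ref{structure}. By \eqref{qi}, it has density $1-o(1)$ in the unstable plaque of $x$. By Lemma~\ref{density}(2), it contains a point $z\notin\cB$ of that plaque. Then $\Delta^+(z)\ge\Theta^{-3}/T$ and $|\Delta^+(z)-\Delta^-(z)|\le Ce^{-m}$. Since $\Theta\ge T$, the first inequality follows.

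\emph{Second inequality.} Let $\rho_2=\Theta^{-12/\alpha}$ and $Y=\{\angle(E^-,E^+)>\Theta^{-12}\}$. Consider the three boxes
$$Q(x,\rho_2),\qquad Q(x;\rho_2,\rho_0),\qquad Q(x;\rho_0,\rho_2).$$
Cover each of them by boxes of radius $\rho_2^{2/\alpha}$. These lie in the doubled box, because the bracket is $\alpha$-H\"older. By Proposition~\ref{small}, $Y$ has density $o(1)$ in all three.

By Proposition~\ref{structure}(1) with $b=9$, and Lemma~\ref{maximal}, we may discard a set of measure $O(T^{-7})$ and assume that the non-regular points of $\cA^-\cap\cA^+$ have density at most $1/T$ in $Q(x,\rho_2)$. The sets $\cA^\pm$ have density $1-o(1)$ there, by \eqref{qi}. So there is a regular point $x'=[y',z']\in Q(x,\rho_2)\setminus Y$ such that $Y$ has density $o(1)$ in both $[y',W^u_{\rho_0}(x)]$ and $[W^s_{\rho_0}(x),z']$.

Let $p$ be the nearest-point projection from $W^u_{\rho_0}(x)$ to the local unstable leaf of $x'$. The function
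$$F(z)=\frac{E^-(z)\times E^-(p(z))}{|E^-(x)|\,|E^-(x')|}$$
has $C^r$ norm at most $C\Theta^2$. By Lemma~\ref{density}(2), the points $z\notin\cB$ with $[y',z]\notin Y$ have density $1-o(1)$ in $W^u_{\rho_0}(x)$. For such $z$, the points $z$, $[y',z]$ and $p(z)$ are within $C\rho_2^\alpha=C\Theta^{-12}$ of each other. Consecutive terms of the list
$$E^-(z),\quad E^+(z),\quad E^+([y',z]),\quad E^-([y',z])$$
make angles at most $C\Theta^{-11}$. The middle step uses $N^s(E^+,z)\le\Theta$. Also
$$|E^-([y',z])-E^-(p(z))|\le C\Theta^{-11}|E^-(x')|.$$
Hence $|F(z)|\le C\Theta^{-9}$ for these $z$.

Take $r$ so large that $\rho_0^r\le\Theta^{-12}$. Then \eqref{interp}, with $\nu=r-1$, gives $|F(x)|\le C\Theta^{-9}$. Since $p(x)$ is within $C\Theta^{-12}$ of $x'$, we obtain $\angle(E^-(x),E^-(x'))\le C\Theta^{-9}$. Exchanging the two laminations gives the same bound for $E^+$. As $x'\notin Y$, this proves \eqref{twoclaims}.
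\end{proof}

\section{Growth and conclusion}\label{s_growth}

\subsection{Growth modulo the equator}

\begin{proposition}\label{growth}
Let $t_0\in[0,J]$ and $H\ge\tau J$, and let $v$ be a field with values in $\RR^d$. The following holds outside a set of measure $O(T^{-9})$. Suppose that $x$ is clean at $t_0$, and that at $x_{t_0}$
$$N^u(v,\cdot)\le e^H\quad\text{and}\quad\dist(v,E^+_{t_0})\ge e^{-H}|v|.$$
Then
$$\dist(A_{t_0,J}v,E_J^+)\ge e^{-C_1H}\dist(v,E^+_{t_0}).$$
\end{proposition}

\begin{proof}
Write $v_t=A_{t_0,t}v$. Each step multiplies $\dist(v_t,E_t^+)$ by at least $e^{-L}$. So we may assume that $H\le J$ and $J-t_0>C_1H/L$.

\emph{Step 1: replacing $E^+$ by a field that is smooth on the unstable leaf.}
Let $t_1$ be the first multiple of $J_1$ that is at least $t_0+J_1$. Fix $\nu=\lceil80L/(\kappa\chi\tau)\rceil$, so that $e^{-m}\le\rho_1^{\kappa\nu}\le e^{-20LJ}$. Consider the cells of size $\rho_1$. On each associated box in which $f^{t_1}(\cB)$ has density $o(1)$, apply Lemma~\ref{aux}(2) to $E^-_{t_1}$ and $E^+_{t_1}$. Let $\zeta$ be the $k$-field given by Lemma~\ref{glue}.

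By the dual of Lemma~\ref{density}(3), the hypotheses hold for the box and the stable fiber of $x_{t_1}$. So, outside a set of measure $O(\rho_1^c)$, the field $\zeta$ is $(J_1/2)$-tame at $x_{t_1}$ and $\angle(\zeta,E^+_{t_1})\le e^{-19LJ}$ there. Put $\zeta_t=A_{t_1,t}\zeta$. For $t_1\le t\le J$ we have
$$\angle(\zeta_t,E_t^+)\le e^{-17LJ}\quad\text{and}\quad\dist(v_t,E_t^+)\ge e^{-3LJ}|v_t|.$$
Thus $\dist(v_t,\zeta_t)$ and $\dist(v_t,E_t^+)$ agree up to a factor $2$.

The $(k+1)$-fields $F_t=v_t\wedge\zeta_t$ do not depend on the orbit under consideration. By \eqref{chain}, $F_{t_1}$ is $11LH$-tame at $x_{t_1}$. Put $t_2=t_1+\lceil22LH/\chi\rceil$. By Lemma~\ref{regen}, outside a set of measure $O(T^{-9})$, we have $N^u(F_t,x_t)\le\Theta$ for all $t_2\le t\le J$.

\emph{Step 2: most blocks are good.}
For $t\in\ell\ZZ\cap[t_2,J-\ell]$, write $B=A_{t,t+\ell}$ and $B'=A_{t+\ell,t+2\ell}$. Consider three conditions.
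\begin{itemize}
\item[(i)] $x_t\in G(\ell,n_i)$, $\|B\|,\|B'\|\le e^{\tau\ell}$, $\|{\wedge^2B}\|\le e^{(\tau-\gamma)\ell}$ and $\|B'B\|\ge e^{-\tau\ell}$.
\item[(ii)] $\|B|F_t\|>e^{-2\tau\ell}$, or else $x_t\notin G(\ell,n_i)$.
\item[(iii)] $\|B'|E^+_{t+\ell}\|\le e^{-\gamma\ell/2}$.
\end{itemize}
We claim that each fails for at most $\tau J/\ell$ values of $t$, outside a set of measure $O(e^{-J/\ell})$.

For (i), this follows from Lemmas~\ref{upper} and~\ref{count}, with \eqref{local} and \eqref{qi}.

For (ii), take the set where (ii) fails and $N^u(F_t,x_t)\le\Theta$. Its $\cF_{\le t+C_0\ell}$-saturation lies in $f^{-t}X(F_t,\ell,n_i)$. By Corollary~\ref{irred}, it has conditional measure $o(1)$ given $\cF_{\le t}$. So Lemma~\ref{count} applies.

For (iii), let $X_s$ be the $\cF_{\ge s-C_0\ell}$-saturation of
$$\big\{N^s(E_s^+,x_s)\le\Theta,\ \|A_{s,s+\ell}|E_s^+\|>e^{-\gamma\ell/2}\big\}\setminus O^+_{s+C_0\ell}.$$
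Our point lies outside $O^+_{t_0}$, by Lemma~\ref{density}. So it belongs to $X_{t+\ell}$ whenever (iii) fails. We estimate the conditional measure of $X_s$ given $\cF_{\ge s+C_0\ell}$. The part $X_s\cap\cB$ contributes at most $\beta$, by the definition of $O^+$. On $X_s\setminus\cB$, the field $E_s^-$ is within $e^{-m}$ of $E_s^+$ and has $N^u\le\Theta$. So the $\cF_{\le s+C_0\ell}$-saturation of $X_s\setminus\cB$ lies in
$$\{\|A_{s,s+\ell}|E_s^-\|>e^{-3\gamma\ell/5}\},$$
which has measure $o(1)$ by Proposition~\ref{structure}(3). By \eqref{qi}, this part contributes $o(1)$ too. Now apply the dual of Lemma~\ref{count}.

\emph{Step 3: growth on a good block.}
Suppose that (i)--(iii) hold. Take a unit vector $w\in F_t$ with $|Bw|\ge e^{-2\tau\ell}$. By \eqref{three},
$$|B'Bw|\ge e^{-\tau\ell}\big(e^{-3\tau\ell}-e^{(2\tau-\gamma)\ell}\big).$$
On the other hand, by (iii),
$$|B'Bw|\le e^{\tau\ell}\dist(Bw,\zeta_{t+\ell})+2e^{(\tau-\gamma/2)\ell}.$$
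Hence $\dist(Bw,\zeta_{t+\ell})\ge e^{-6\tau\ell}$. Since $F_t/\zeta_t$ is one-dimensional,
$$\dist(v_{t+\ell},\zeta_{t+\ell})\ge e^{-6\tau\ell}\dist(v_t,\zeta_t).$$

At all other times we use the trivial bound. The total loss in the exponent is at most
$$L(t_2-t_0)+6\tau J+3L\tau J+O(\ell)\le C_1H.\qedhere$$
\end{proof}

\subsection{Growth across the window}
Put $J_2=\lfloor J/(3C_0)\rfloor$.

\begin{proposition}\label{window}
$\mu\{\|A^{2J_2}\|<e^{-\gamma J_2/10}\}=O(T^{-7a/2})$.
\end{proposition}

\begin{proof}
For $t_0\in[0,J]$, consider the fields $v=A_{0,t_0}e$, with $e$ in the standard basis. Consider also the fields $\eta=\iota_\omega(*E^+_{t_0})$, where $*$ is the Hodge operator. There are $O(T)$ of these fields in all. Discard a set of measure $O(T^{-5})$ so that:
\begin{itemize}
\item Proposition~\ref{trans} holds;
\item Proposition~\ref{growth} holds for every $v$ with $H=3C_1\tau J$, and its dual holds for every $\eta$ with $H=\tau J$;
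\item every $v$ satisfies $N^u(v,x_{t_0})\le\Theta$ (Lemma~\ref{regen});
\item $\|A_{s,t}\|\le e^{\tau J}$ for all $0\le s\le t\le J$ (Lemma~\ref{upper}).
\end{itemize}

Let $x$ be a remaining point that is clean at $t_0$. The vectors $\eta$ span $(E^+_{t_0})^\perp$. By Proposition~\ref{trans}, one of them satisfies
$$\dist(\eta,(U^-_{t_0})^\perp)\ge c\Theta^{-8}|E^+_{t_0}|\ge c\Theta^{-8}|\eta|.$$
In particular $N^s(\eta,x_{t_0})\le C\Theta^9$. The dual of Proposition~\ref{growth} gives
$$|A_{0,t_0}^\top\eta|\ge c\Theta^{-8}e^{-C_1\tau J}|\eta|.$$
So one of the fields $v$ satisfies $|\langle\eta,v\rangle|\ge e^{-2C_1\tau J}|\eta|$, and hence $\dist(v,E^+_{t_0})\ge e^{-2C_1\tau J}$. Since $|v|\le e^{\tau J}$, Proposition~\ref{growth} applies to $v$. It gives $\|A_{0,J}\|\ge e^{-5C_1^2\tau J}$. With $s=\lfloor J/2\rfloor$, the choice of $\tau$ yields
\begin{equation}\label{middle}
\|A_{s,s+2J_2}\|\ge e^{-7C_1^2\tau J}\ge e^{-\gamma J_2/20}.
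\end{equation}

Let $Y$ be the $\cF_{[0,J]}$-saturation of $\{\|A_{s,s+2J_2}\|<e^{-\gamma J_2/10}\}$. By \eqref{local}, no point of $Y$ satisfies \eqref{middle}. By Lemma~\ref{two},
$$\mu\big(Y\setminus(\cO^-\cup\cO^+)\big)=O(T^{-7a/2}).$$
By \eqref{qi}, $\mu(Y\cap\cO^\pm)\le C\mu(\cO^\pm)\mu(Y)=o(\mu(Y))$. Therefore $\mu(Y)=O(T^{-7a/2})$.
\end{proof}

\subsection{Completing the proof}
Consider the blocks $B_l=A_{T+lJ_2,\,T+(l+1)J_2}$, $l\in\ZZ$, that are contained in $[0,2T]$. There are $O(T^{3a})$ of them. Put $K=e^{\gamma J_2/10}$. By Proposition~\ref{window} and Lemma~\ref{upper}, outside a set of measure $O(T^{-a/2})$ all the blocks satisfy
$$\|B_l\|\le K,\qquad\|{\wedge^2B_l}\|\le K^{-9},\qquad\|B_{l+1}B_l\|\ge K^{-1}.$$

By \eqref{three}, if $\|PB_l\|\ge K^{-3}\|P\|$ and $\|B_lP'\|\ge K^{-3}\|P'\|$, then
\begin{equation}\label{aval}
\|PB_lP'\|\ge\|PB_l\|\,\|B_lP'\|/(2K).
\end{equation}
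Let $P'_l$ be the product of the blocks before $B_l$, and $P_l$ the product of those after it. We claim that $\|B_lP'_l\|\ge K^{-3}\|P'_l\|$ for every $l$. For the first block this holds because its norm is at least $K^{-2}$. The inductive step is \eqref{aval} with $P=B_{l+1}$. By transposition, $\|P_lB_l\|\ge K^{-3}\|P_l\|$ for every $l$ as well.

Now \eqref{aval} with $l=0$ gives $\|P_0B_0P'_0\|\ge K^{-8}\|P_0\|\|P'_0\|$. Hence
$$\|A_{0,2T}\|\ge e^{-CJ}\|A_{T,2T}\|\,\|A_{0,T}\|$$
outside a set of measure $O(T^{-a/2})$. On that set the logarithms of these norms are $O(T)$. Integrating, we obtain
$$S(2T)\ge2S(T)-CJ-CT^{1-a/2}\ge2S(T)-T^{1-a_0}$$
for all large $j$ in our subsequence. This proves Theorem~\ref{doubling}, and with it Theorems~\ref{A} and~\ref{B}.

\end{document}
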